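# The Rectangular Pulse Maximizes the Output Energy of Amplitude-Limited Low-Pass Channels

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much energy a real, amplitude-limited input can deliver through an ideal low-pass filter. Wyner posed the filtered-energy problem for time-limited inputs in 1987. Computations by Honig and Steiglitz in 1992 supported the conjecture that, in the ideal low-pass case, a single rectangular pulse is optimal. We prove this conjecture for every time-bandwidth product and show that the optimum is unique up to sign.

We then consider nonnegative inputs with prescribed area and arbitrary support, and prove that the rectangular pulse is again the only optimum. In particular, among all sets of given measure, intervals maximize the low-frequency energy of the indicator function. This was previously known for small time-bandwidth products and for unions of two intervals.

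Both proofs show that every transition of an optimal input leaks a definite amount of energy out of band. The results extend to all filters with a nonincreasing magnitude response.

## 1 Introduction

In magnetic recording and in many radio and optical links, the transmitter is limited by peak amplitude rather than by energy. The reliability of detection, however, depends on the energy that survives the channel filter. Under an energy constraint, the best time-limited input for an ideal low-pass filter solves an eigenvalue problem and is a prolate spheroidal wave function [1]. Under an amplitude constraint, one has to maximize a convex quadratic form over an infinite-dimensional cube. Its kernel changes sign, so there is no evident reason why switching the input should not help.

### 1.1 Problem Statement

Let the passband be $[-W,W]$, and normalize the peak amplitude to one. We address two questions.

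- **Problem A.** Among real inputs with $|x|\le1$ that vanish outside $[0,T]$, does the constant input have the largest in-band energy?
- **Problem B.** Among sets $B\subset\mathbb R$ of measure $T$, does an interval maximize the in-band energy of the indicator function $\mathbf 1_B$?

In Problem A the support is fixed and the signs are free. In Problem B the sign is fixed and the support is free.

### 1.2 Literature Review

Problem A is the ideal low-pass case of the first of two open problems posed by Wyner [2]. Honig and Steiglitz [3] showed that an optimal input satisfies a fixed-point equation, and used it to compute local optima. Their numerical results support the conjecture that a single square pulse is the global optimum. The conjecture is immediate when $2WT\le1$, since the kernel is then nonnegative. We are not aware of a proof for general $WT$.

Problem B comes from rearrangement inequalities. Donoho and Stark [4] proved that symmetric decreasing rearrangement does not decrease the in-band energy of a function whose support has measure $T$, provided that $2WT\le0.8$. For general functions this fails beyond a slightly larger critical value; see [5]. For indicator functions, Oganesyan [5] extended the range to $2WT\le4/3$, studied properties of extremal sets, and treated unions of two intervals for all $WT$. The case of arbitrary sets and arbitrary $WT$ was left open there.

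Recently, Abreu and Speckbacher [6] settled the Donoho–Stark conjecture, which says that intervals are optimal supports under an *energy* constraint. That theorem compares the largest eigenvalues of two concentration operators. It does not compare the in-band energies of the two indicator functions, and it does not involve an amplitude constraint.

### 1.3 Main Contributions

- We answer Problem A affirmatively for all $W,T>0$ and determine all optimal inputs (Theorem 1).
- We answer Problem B affirmatively for all $W,T>0$. The result holds for all inputs with $0\le x\le1$ and area $T$, and includes the equality case (Theorem 2).
- We extend both results to filters with a nonincreasing magnitude response, and identify the optimal binary signal set for these channels (Section 5).

The two proofs follow the same plan. A rectangular pulse that is not too short leaks less than a fixed amount of energy, however long it is. The transitions of an optimal input are well separated, because otherwise merging two of them would increase the objective. A band-limited output cannot follow a transition quickly, so each transition contributes its own share of leakage. This way of charging energy to transitions is familiar from phase-transition models [7]. It leaves only one nontrivial configuration in each problem, which is excluded by an explicit formula.

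## 2 System Model

### 2.1 Channel Model

Inputs are real and square integrable, and inputs that agree almost everywhere are identified. The output energy of the ideal low-pass channel is

$$
E_W(x)\triangleq\int_{-W}^{W}|\hat x(f)|^2\,df,\qquad \hat x(f)\triangleq\int_{\mathbb R}x(t)e^{-2\pi ift}\,dt .
$$

We write $r_T\triangleq\mathbf 1_{[0,T]}$ for the rectangular pulse and $|B|$ for the Lebesgue measure of $B$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb R)$. We also put $\operatorname{sinc}t\triangleq(\sin t)/t$ and $\operatorname{Si}(t)\triangleq\int_0^t\operatorname{sinc}u\,du$.

### 2.2 Preparations and Definitions

Replacing $x(t)$ by $x(t/(2\pi W))$ changes the bandwidth to $1/(2\pi)$ and multiplies durations, areas and energies by $2\pi W$. **In all proofs we therefore take $W=1/(2\pi)$.** The channel is then the orthogonal projection

$$
Lx\triangleq s*x,\qquad s(t)\triangleq\frac{\operatorname{sinc}t}{\pi}=\frac1\pi\int_0^1\cos(\omega t)\,d\omega .
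$$

Its output energy is $Q(x)\triangleq\|Lx\|^2=\langle x,Lx\rangle$. We have

$$
Q(x+h)=Q(x)+2\langle h,Lx\rangle+Q(h). \tag{1}
$$

The *leakage* of $x$ is

$$
\|x-Lx\|^2=\|x\|^2-Q(x). \tag{2}
$$

For $t\ge0$, let $K(t)\triangleq\cos t+t(\operatorname{Si}(t)-\pi/2)$. The output energy of a rectangular pulse of length $t$ is

$$
q(t)\triangleq Q(r_t)=2\int_0^t(t-u)s(u)\,du=t-\frac2\pi\bigl(1-K(t)\bigr). \tag{3}
$$

Hence $q'=(2/\pi)\operatorname{Si}$ and $q''=2s$. By Lemma A.2 in the Appendix, the leakage of the rectangular pulse satisfies

$$
T-q(T)\le\frac2\pi\cdot1.119<0.713\qquad\text{for }T\ge\pi . \tag{4}
$$

The leakage caused by overshoot will be expressed through the function

$$
\Omega(M)\triangleq\frac8{15}(M-1)^{5/2}\Bigl(\frac2M\Bigr)^{1/2},\qquad M\ge1 .
$$

## 3 Analysis of Time-Limited Inputs

### 3.1 Main Result

**Theorem 1.** *Let $W,T>0$ and $\theta\triangleq2\pi WT$. If $x$ is real, $|x|\le1$, and $x=0$ outside $[0,T]$, then*

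$$
E_W(x)\le E_W(r_T)=\frac{2T}{\pi}\left(\operatorname{Si}(\theta)-\frac{1-\cos\theta}{\theta}\right).
$$

*Equality holds if and only if $x=\pm r_T$.*

**Remark 1.** The restriction to real inputs is necessary. Take $W=1/(2\pi)$, and let $\psi$ be real, bounded and supported in $[0,T]$. As $\eta\to0$,

$$
Q(e^{i\eta\psi}r_T)=q(T)+\eta^2\Bigl(\langle\psi^2,1-Lr_T\rangle-\|\psi-L\psi\|^2\Bigr)+O(\eta^3).
$$

Choose $\psi(t)=\chi(t/R)\cos(t/2)$ with a real nonzero $\chi\in C_c^\infty(1,2)$. As $T\to\infty$, the function $1-Lr_T$ converges locally uniformly to

$$
\frac12-\frac{\operatorname{Si}(t)}\pi=\frac{\cos t}{\pi t}+O(t^{-2}).
$$

If we then let $R\to\infty$, the inner product tends to $(4\pi)^{-1}\int\chi(u)^2u^{-1}du>0$, while the leakage of $\psi$ tends to zero. Thus a phase-modulated pulse beats $r_T$ when $T$ is large.

### 3.2 Proof of Theorem 1

Let $I=[0,T]$. The admissible inputs form a weakly compact subset of $L^2(I)$. The form $Q$ is weakly continuous on this set, since its kernel is square integrable on $I\times I$. Hence a maximizer exists. Let $x$ be any maximizer and put $y=Lx$. It suffices to prove that $x=\pm r_T$.

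*1) Structure of a maximizer.* We first recover the fixed-point condition of [3]. Since $Q(x)\ge q(T)>0$, the entire function $y$ is not identically zero, so it has finitely many zeros in $I$. Let $x'=\operatorname{sgn}(y)\mathbf 1_I$. Unless $x=x'$, we have $\langle x'-x,y\rangle>0$, and (1) gives $Q(x')>Q(x)$. Therefore $x=\operatorname{sgn}(y)\mathbf 1_I$.

Thus $x$ alternates between $+1$ and $-1$ at finitely many points $0<z_1<\dots<z_n<T$, and $y(z_j)=0$ for each $j$. Suppose for contradiction that $n\ge1$. The sets $I_\pm\triangleq\{x=\pm1\}$ then have positive measure, and maximality gives

$$
c\triangleq\langle\mathbf 1_{I_+},L\mathbf 1_{I_-}\rangle=\frac{q(T)-Q(x)}4\le0 . \tag{5}
$$

Since $s>0$ on $(-\pi,\pi)$, this forces $T>\pi$. By (2) and (4),

$$
\|x-y\|^2=T-Q(x)<0.713 . \tag{6}
$$

*2) Both signs occupy a set of substantial measure.* For $t\in I$, one of $t$ and $T-t$ is at least $\pi/2$. Lemma A.1(b) gives

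$$
Lr_T(t)=\frac{\operatorname{Si}(t)+\operatorname{Si}(T-t)}\pi\ge\frac{1.37}\pi .
$$

Since $s\le1/\pi$, we obtain

$$
c=\langle\mathbf 1_{I_\pm},Lr_T\rangle-Q(\mathbf 1_{I_\pm})\ge\frac{|I_\pm|\,(1.37-|I_\pm|)}{\pi}.
$$

Together with (5), this yields

$$
|I_+|\ge1.37,\qquad |I_-|\ge1.37 . \tag{7}
$$

*3) One sign change is impossible.* If $n=1$, then $I_+$ and $I_-$ are adjacent intervals of lengths $a,b\ge1.37$. Hence $2c=q(T)-q(a)-q(b)$. By (3) and Lemma A.2,

$$
\pi c=1-K(a)-K(b)+K(T)\ge1-2(0.181)-0.119>0,
$$

which contradicts (5). Thus $n\ge2$.

*4) The sign changes are separated.* Put $M\triangleq\max\{4/3,\sup|y|\}$. By Lemma A.3(a), $|y'|\le M$ and $|y''|\le M$.

Let $J=(z_j,z_{j+1})$ have length $\ell$. By (1), reversing the sign of $x$ on $J$ changes $Q$ by $4q(\ell)-4\int_J|y|$. This change is nonpositive. Lemmas A.1(c) and A.3(b) therefore give

$$
\frac1\pi\Bigl(1-\frac{\ell^2}{36}\Bigr)\le\frac{M\ell}{12}.
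$$

If $M\ell\le2$, then $\ell\le3/2$, so the left side exceeds $0.29$ while the right side is at most $1/6$. Hence

$$
z_{j+1}-z_j>2/M\qquad(1\le j<n). \tag{8}
$$

*5) Counting the leakage.* We have the pointwise bound

$$
(x-y)^2\ge(1-|y|)_+^2\,\mathbf 1_I+(|y|-1)_+^2 , \tag{9}
$$

where $u_+\triangleq\max\{u,0\}$. Also, $|y(t)|\le M|t-z_j|$. Consider a one-sided neighborhood of $z_j$ of length $\lambda\le1/M$ contained in $I$. Its contribution to the integral of the first term in (9) is at least

$$
\int_0^\lambda(1-Mu)^2\,du=\frac{1-(1-M\lambda)^3}{3M}.
$$

By (8), each interval $(z_j,z_{j+1})$ contains two disjoint such neighborhoods of length $1/M$.

If $n\ge3$, the first term in (9) therefore has integral at least $4/(3M)$.

If $n=2$, the two outer intervals carry the same sign. By (7), one of them has length at least $0.685>0.9/M$. It contributes at least $0.999/(3M)$, in addition to the $2/(3M)$ from the middle interval.

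In both cases, the first term in (9) has integral at least $0.999/M$.

If $M>1.4$, then $M=\max|y|$. Lemma A.3(c), applied to $y$ or $-y$, shows that the second term in (9) has integral at least $2\Omega(M)$. Lemma A.4 now gives $\|x-y\|^2>0.713$ for every value of $M$, contradicting (6).

Therefore $n=0$ and $x=\pm r_T$. The formula for $E_W(r_T)$ follows from (3) by rescaling. $\blacksquare$

## 4 Analysis of Nonnegative Inputs with Arbitrary Support

### 4.1 Main Result

**Theorem 2.** *Let $W,T>0$. If $x$ is measurable, $0\le x\le1$, and $\int_{\mathbb R}x=T$, then*

$$
E_W(x)\le E_W(r_T).
$$

*Equality holds if and only if $x$ is a translate of $r_T$. In particular, every measurable set $B$ with $0<|B|<\infty$ satisfies*

$$
\int_{-W}^{W}\bigl|\widehat{\mathbf 1_B}(f)\bigr|^2df\le\int_{-W}^{W}\frac{\sin^2(\pi|B|f)}{(\pi f)^2}\,df ,
$$

*with equality only when $B$ is an interval up to a null set.*

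Here the support may spread to infinity, so we penalize its diameter. We also let the measure vary, which allows us to fill a gap or delete a component.

Let $\mathcal B_N$ be the family of unions of at most $N$ pairwise disjoint, nondegenerate compact intervals. It includes the empty set, whose diameter is taken to be zero. Define

$$
\Phi_\varepsilon(B)\triangleq Q(\mathbf 1_B)-q(|B|)-2\varepsilon\operatorname{diam}B .
$$

**Proposition 1.** *Let $N\ge1$ and $0\le\varepsilon\le0.1$. Every maximizer of $\Phi_\varepsilon$ on $\mathcal B_N$ is an interval or the empty set.*

**Remark 2.** The proof has three cases. Cases I and II essentially recover the small-measure and two-interval results of [5], in the form needed here. They are included to keep the proof self-contained. Case III is the new step.

### 4.2 Proof of Proposition 1

Suppose that a maximizer $B$ has $n\ge2$ components. Put

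$$
T=|B|,\qquad y=L\mathbf 1_B,\qquad \tau=\frac{q'(T)}2=\frac{\operatorname{Si}(T)}\pi,\qquad \mu=\sup|y''| .
$$

A *gap* means a bounded component of $\mathbb R\setminus B$. Comparison with the empty set gives

$$
Q(\mathbf 1_B)\ge q(T). \tag{10}
$$

We derive two necessary conditions and then contradict (10).

First, differentiating $\Phi_\varepsilon$ with respect to an endpoint $z$ of a component gives

$$
y(z)=\begin{cases}\tau+\varepsilon,& z\in\{\min B,\max B\},\\ \tau,&\text{otherwise.}\end{cases} \tag{11}
$$

Second, let $J$ be a gap or a component, of length $\ell$. By (1) and Taylor's formula for $q$, filling a gap $J$ changes $\Phi_\varepsilon$ by

$$
2\int_J(y-\tau)+q(\ell)-2\int_0^\ell(\ell-u)\,s(T+u)\,du .
$$

Deleting a component $J$ changes it by

$$
-2\int_J(y-\tau)+q(\ell)-2\int_0^\ell(\ell-u)\,s(T-u)\,du+2\varepsilon d,
$$

where $d\ge0$ is the decrease in diameter. Both changes are nonpositive.

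For a gap or an inner component, (11) and Lemma A.3(b) give $\int_J|y-\tau|\le\mu\ell^3/12$. For the first or last component, they give $\int_J(y-\tau)\le\varepsilon\ell+\mu\ell^3/12$. In that case $d\ge\ell$, so the term $2\varepsilon d$ absorbs the extra error.

Let $\sigma$ be an upper bound for $\operatorname{sinc}$ on $[T,T+\ell]$ if $J$ is a gap, and on $[T-\ell,T]$ if $J$ is a component. Using Lemma A.1(c), we obtain in every case

$$
0\ge-\frac{\mu\ell^3}6+\frac{\ell^2}\pi\Bigl(1-\frac{\ell^2}{36}-\sigma\Bigr).
$$

Equivalently,

$$
\frac\pi6\,\mu\ell+\frac{\ell^2}{36}\ge1-\sigma . \tag{12}
$$

*1) Case I: $T\le4.2$.* Suppose first that $T\le2.75$. The map $t\mapsto|B\cap(-\infty,t]|$ carries Lebesgue measure on $B$ to Lebesgue measure on $[0,T]$. It does not increase distances, and it strictly decreases distances between different components. By Lemma A.1(a), the kernel $s(t-t')$ does not decrease under this map, and it increases on a set of pairs of positive measure. Hence $Q(\mathbf 1_B)<q(T)$, contradicting (10).

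Now suppose that $2.75<T\le4.2$. Lemma A.1(d) gives $\mu\le T/(3\pi)\le1.4/\pi$. For a gap we may take $\sigma=0.14$ in (12). Since

$$
\frac{1.4}6(2.75)+\frac{2.75^2}{36}<0.852<0.86,
$$

every gap is longer than $2.75$. Thus $s(t-t')\le0.14/\pi$ whenever $t$ and $t'$ lie in different components.

Let $\ell_1,\dots,\ell_n$ be the lengths of the components, and put $p(t)\triangleq q(t)-0.14\,t^2/\pi$. Then

$$
Q(\mathbf 1_B)-q(T)\le\sum_jq(\ell_j)+\frac{0.14}\pi\Bigl(T^2-\sum_j\ell_j^2\Bigr)-q(T)=\sum_jp(\ell_j)-p(T).
$$

For $0<t\le4.2$, we have $\operatorname{sinc}(t/2)\ge\operatorname{sinc}2.1>0.41$, and hence

$$
\frac{d}{dt}\,\frac{p(t)}t=\frac{\operatorname{sinc}^2(t/2)-0.14}{\pi}>0 .
$$

Therefore $\sum_jp(\ell_j)<p(T)$, again contradicting (10).

*2) Case II: $T>4.2$ and $n=2$.* Let the components have lengths $a,b$, and let the gap have length $g$. The function $y''$ is a signed sum of four translates of $s'$, so $\mu\le2/\pi$. Thus (12) implies

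$$
\frac\ell3+\frac{\ell^2}{36}\ge1-\sigma .
$$

For the gap, take $\sigma=0.14$. The left side equals $0.8225$ at $\ell=2.1$, so $g>2.1$.

If a component had length $\ell\le1.8$, then $T-\ell>2.4$ and we could take $\sigma=0.29$. The left side would be at most $0.69<0.71$. Hence $a,b>1.8$.

In particular, $a,b,g>1$, their pairwise sums exceed $\pi$, and $a+b+g>6.3>2\pi$. Expanding the quadratic form gives

$$
Q(\mathbf 1_B)=q(a)+q(b)+q(g)-q(a+g)-q(b+g)+q(a+b+g).
$$

By (3) and Lemma A.2,

$$
\begin{aligned}
\frac\pi2\bigl(q(T)-Q(\mathbf 1_B)\bigr)
&=1-K(a)-K(b)-K(g)\\
&\quad+K(a+b)+K(a+g)+K(b+g)-K(a+b+g)\\
&\ge1-3(0.181)-3(0.119)-0.091>0 .
\end{aligned}
$$

This contradicts (10).

*3) Case III: $T>4.2$ and $n\ge3$.* Put $M\triangleq\max\{4/3,\ \sup y-\inf y\}$. Applying Lemma A.3(a) with the midpoint of the range of $y$ gives $|y'|\le M/2$ and $\mu\le M/2$.

Every gap and every component has length greater than $2.36/M$. Indeed, otherwise its length satisfies $\ell\le1.77$, so we may take $\sigma=0.29$ in (12). The left side of (12) would then be at most

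$$
\frac\pi{12}(2.36)+\frac{1.77^2}{36}<0.705<0.71 .
$$

Let $\bar y\triangleq\min\{1,\max\{0,y\}\}$. Pointwise,

$$
(\mathbf 1_B-y)^2\ge(\mathbf 1_B-\bar y)^2+(y-1)_+^2+(-y)_+^2 . \tag{13}
$$

By Lemma A.1(b), $0.43<\tau<0.59$. Let $z$ be an endpoint of a component and put $v=y(z)$. By (11), $0.43<v<0.69$. Attach to $z$ an interval of length $2(1-v)/M$ on the side of $B$, and an interval of length $2v/M$ on the other side.

Each attached interval that points into a component or a gap has length at most $1.18/M$. The remaining two point into the unbounded components of $\mathbb R\setminus B$. Hence all the attached intervals have disjoint interiors, and none crosses another endpoint.

By the slope bound, the two intervals attached to $z$ contribute to the integral of $(\mathbf 1_B-\bar y)^2$ at least

$$
\int_0^{2(1-v)/M}\Bigl(1-v-\frac{Mu}2\Bigr)^2du+\int_0^{2v/M}\Bigl(v-\frac{Mu}2\Bigr)^2du
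=\frac{2\bigl((1-v)^3+v^3\bigr)}{3M}\ge\frac1{6M}.
$$

There are at least six endpoints. Thus the first term in (13) has integral at least $1/M$.

If $M>1.4$, then $M=\sup y-\inf y$. The numbers $\delta_1=(\sup y-1)_+$ and $\delta_2=(-\inf y)_+$ therefore satisfy $\delta_1+\delta_2\ge M-1$. By Lemma A.3(c) and convexity, the last two terms in (13) have total integral at least

$$
\frac{16}{15}\Bigl(\frac4M\Bigr)^{1/2}\bigl(\delta_1^{5/2}+\delta_2^{5/2}\bigr)
\ge\frac{32}{15}\Bigl(\frac4M\Bigr)^{1/2}\Bigl(\frac{M-1}2\Bigr)^{5/2}=\Omega(M).
$$

Lemma A.4, together with (2) and (4), now gives

$$
T-Q(\mathbf 1_B)=\|\mathbf 1_B-y\|^2>0.713>T-q(T).
$$

This contradicts (10). $\blacksquare$

### 4.3 Proof of Theorem 2

*1) Finite unions of intervals.* Fix $N$ and $0<\varepsilon\le0.1$. Describe a set by endpoints $0=z_1\le z_2\le\dots\le z_{2N}$, and consider

$$
Q(\mathbf 1_B)-q(|B|)-2\varepsilon z_{2N},\qquad B=\bigcup_{j=1}^N[z_{2j-1},z_{2j}].
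$$

This expression is continuous in the endpoints. It tends to $-\infty$ as $z_{2N}\to\infty$, because $|K|\le1$ gives

$$
Q(\mathbf 1_B)-q(|B|)\le|B|-q(|B|)\le4/\pi .
$$

It therefore has a maximum. Deleting degenerate intervals and merging touching ones does not increase the diameter. By translation invariance, we obtain a maximizer of $\Phi_\varepsilon$ on $\mathcal B_N$.

By Proposition 1, the maximum is nonpositive. Letting $\varepsilon\to0$ gives $Q(\mathbf 1_B)\le q(|B|)$ for every finite union of bounded intervals.

*2) General inputs.* Approximation in measure extends this inequality to all sets of finite measure. Now let $0\le x\le1$ and $\int x=T$. Inside each interval $[j/k,(j+1)/k)$, choose a subinterval whose length is the integral of $x$ over that interval. Let $B_k$ be the union of these subintervals. Then $|B_k|=T$, and $\mathbf 1_{B_k}\to x$ weakly in $L^2$. Weak lower semicontinuity gives

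$$
Q(x)\le\liminf_{k\to\infty}Q(\mathbf 1_{B_k})\le q(T).
$$

*3) Equality.* Suppose that $Q(x)=q(T)$. Then $x$ maximizes $Q(x')-q(\int x')$ over the convex set of integrable functions with $0\le x'\le1$. Put $y=Lx$ and $\tau=\operatorname{Si}(T)/\pi>0$. Differentiating along a segment gives

$$
\int(x'-x)(y-\tau)\le0
$$

for every admissible $x'$.

Since $y$ is entire and tends to zero at infinity, the set $\{y=\tau\}$ is finite and the set $\{y>\tau\}$ is bounded. Taking $x'=\mathbf 1_{\{y>\tau\}}$ shows that $x=x'$. Thus $x=\mathbf 1_B$ for some $N$ and some $B\in\mathcal B_N$ that maximizes $\Phi_0$. By Proposition 1, $B$ is an interval. $\blacksquare$

## 5 Extension to General Low-Pass Channels

Let $H$ be a bounded frequency response such that $|H|$ is even and nonincreasing on $[0,\infty)$. Butterworth and raised-cosine filters are examples. The output energy is $E_H(x)\triangleq\int|H|^2|\hat x|^2$.

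**Corollary 1.** *Every input admissible in Theorem 1 or Theorem 2 satisfies $E_H(x)\le E_H(r_T)$. If $|H|$ is not constant almost everywhere, the equality cases are those of the respective theorem.*

*Proof.* We have

$$
E_H(x)=\int_0^\infty\int_{\{|H|^2>\lambda\}}|\hat x(f)|^2\,df\,d\lambda .
$$

Up to a null set, each level set is empty, a bounded interval centered at zero, or $\mathbb R$. For bounded intervals we apply the relevant theorem. For $\mathbb R$ we use $\|x\|^2\le T$. If $|H|$ is not constant almost everywhere, bounded nondegenerate intervals occur for a set of $\lambda$ of positive measure. This gives the equality statement. $\blacksquare$

**Example 1.** Suppose that one equiprobable bit is sent over such a channel, with $|H|$ not constant almost everywhere and with white Gaussian noise at the output. The two real waveforms $x_0,x_1$ are bounded by one and supported in $[0,T]$. The minimum error probability is a strictly decreasing function of $E_H(x_0-x_1)$. Since $(x_0-x_1)/2$ is admissible in Theorem 1,

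$$
E_H(x_0-x_1)\le4E_H(r_T),
$$

with equality only if $x_0=-x_1=\pm r_T$. Antipodal rectangular pulses are therefore the unique optimal binary signal set.

## 6 Summary

We have shown that, for every time-bandwidth product, the rectangular pulse maximizes the output energy of an ideal low-pass channel in two classes: real amplitude-limited inputs on a fixed interval, and nonnegative amplitude-limited inputs of fixed area. The first result settles the ideal low-pass case of Wyner's filtered-pulse problem. The second proves the Donoho–Stark rearrangement inequality for all indicator functions. Both results hold for every filter with a nonincreasing magnitude response. Non-monotone filters, signed inputs with arbitrary support, and Wyner's second problem on stationary processes are not treated here.

## Appendix A: Useful Lemmas

We use the following values of the sine integral, rounded to six decimals. They can be checked from its power series or from the tables in [8, Chapter 5].

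| $t$ | $\operatorname{Si}(t)$ | $t$ | $\operatorname{Si}(t)$ | $t$ | $\operatorname{Si}(t)$ |
|---|---|---|---|---|---|
| $1$ | 0.946083 | $4.8$ | 1.589975 | $7.9$ | 1.561671 |
| $\pi/2$ | 1.370762 | $4.9$ | 1.569559 | $8$ | 1.574187 |
| $\pi$ | 1.851937 | $2\pi$ | 1.418152 | $11$ | 1.578307 |

**Lemma A.1.**

*(a) The function $\operatorname{sinc}$ is strictly decreasing on $[0,\pi]$. Moreover, $\operatorname{sinc}t\le\operatorname{sinc}2.75<0.14$ for $t\ge2.75$, and $\operatorname{sinc}t<0.29$ for $t\ge2.4$.*

*(b) We have $\operatorname{Si}(t)>0$ for $t>0$, and $1.37<\operatorname{Si}(t)<1.852$ for $t\ge\pi/2$.*

*(c) We have $q(\ell)\ge(\ell^2/\pi)(1-\ell^2/36)$ for $\ell\ge0$.*

*(d) We have $|s|\le1/\pi$, $|s'|\le1/(2\pi)$ and $|s''|\le1/(3\pi)$.*

*Proof.* For (a), monotonicity on $[0,\pi]$ is standard. We have $0.138<\operatorname{sinc}2.75<0.139$ and $\operatorname{sinc}2.4<0.282$. On $[\pi,2\pi]$ the function is nonpositive. On $[2\pi,7.25]$ it is at most $(t-2\pi)/t<0.134$. For $t\ge7.25$ it is at most $1/t<0.138$.

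For (b), the successive lobes of $\operatorname{sinc}$ alternate in sign and decrease in area. Hence $\operatorname{Si}(2\pi)\le\operatorname{Si}(t)\le\operatorname{Si}(\pi)$ for $t\ge\pi$. Since $\operatorname{Si}$ increases on $[0,\pi]$, the claim follows from the table.

Part (c) follows by inserting $\operatorname{sinc}u\ge1-u^2/6$ into (3). Part (d) follows from the integral representation of $s$. $\blacksquare$

**Lemma A.2.** *For $t>0$, we have $|K(t)|\le\min\{1,1/t\}$. Moreover,*

$$
K(t)\le0.181\quad(t\ge1),\qquad K(t)\ge-0.119\quad(t\ge\pi),\qquad K(t)\le0.091\quad(t\ge2\pi).
$$

*Proof.* Integration by parts and a rotation of the contour give

$$
K(t)=\int_1^\infty\frac{\cos\omega t}{\omega^2}\,d\omega
=\operatorname{Re}\left(ie^{it}\int_0^\infty\frac{e^{-ut}}{(1+iu)^2}\,du\right).
$$

These two expressions yield the first claim.

We have $K'=\operatorname{Si}-\pi/2$ and $K''=\operatorname{sinc}$. Thus $K$ is alternately convex and concave between consecutive multiples of $\pi$. The table gives, with errors below $10^{-4}$,

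$$
K(1)\approx-0.0844,\quad K(\pi)\approx-0.1168,\quad K(4.9)\approx0.1804,\quad K(2\pi)\approx0.0409,\quad K(8)\approx-0.1184 .
$$

- On $[1,\pi]$, convexity gives $K<0$.
- On $[\pi,2\pi]$, concavity gives $K\ge K(\pi)>-0.119$. Since $K'(4.8)>0>K'(4.9)>-0.0013$, the maximum is attained in $[4.8,4.9]$. It is at most $K(4.9)+0.00013<0.181$.
- On $[3\pi,11]$, concavity and $K'(11)>0$ show that $K$ increases. Together with $|K(t)|\le1/t$, this gives $-0.107<K\le1/11<0.091$ on $[3\pi,\infty)$.
- On $[2\pi,3\pi]$, convexity and the bounds at the two endpoints give $K\le0.091$. Since $K'(7.9)<0<K'(8)<0.0034$, the minimum is attained in $[7.9,8]$. It is at least $K(8)-0.00034>-0.119$. $\blacksquare$

**Lemma A.3.** *Let $y=Lx$ with $x\in L^2(\mathbb R)$ real. Then $y$ is entire and tends to zero at $\pm\infty$. Furthermore:*

*(a) For every real constant $m$, both $|y'|$ and $|y''|$ are at most $\sup|y-m|$.*

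*(b) Suppose that $|y''|\le\mu$. If an affine function $\Lambda$ agrees with $y$ at both endpoints of an interval $J$ of length $\ell$, then $\int_J|y-\Lambda|\le\mu\ell^3/12$.*

*(c) Suppose that $|y''|\le\mu$ with $\mu>0$. If $h\ge0$ and $\delta=(\sup y-h)_+$, then*

$$
\int_{\mathbb R}(y-h)_+^2\ge\frac{16}{15}\,\delta^{5/2}\Bigl(\frac2\mu\Bigr)^{1/2}.
$$

*Proof.* The function $y$ is the inverse Fourier transform of an integrable function supported on the angular frequencies $[-1,1]$. Hence it is entire of exponential type at most one, and it tends to zero at $\pm\infty$.

Bernstein's inequality [9, Chapter 11] states that an entire function $F$ of exponential type at most one that is bounded on $\mathbb R$ satisfies $\sup_{\mathbb R}|F'|\le\sup_{\mathbb R}|F|$. Applying it to $y-m$ and then to $y'$ proves (a).

For $J=(a,b)$, the linear interpolation error is at most $\mu(t-a)(b-t)/2$. Integrating proves (b).

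For (c), we may assume that $\delta>0$. The supremum is then attained at a point $t_0$ with $y'(t_0)=0$. Hence $y(t_0+u)-h\ge\delta-\mu u^2/2$. Squaring and integrating over $|u|\le(2\delta/\mu)^{1/2}$ proves the claim. $\blacksquare$

**Lemma A.4.** *If $0<M\le1.4$, then $0.999/M>0.713$. If $M>1.4$, then $0.999/M+\Omega(M)>0.713$.*

*Proof.* The first claim follows from $0.999/1.4>0.7135$. The function $\Omega$ is increasing, so the second follows from these lower bounds.

| Range of $M$ | $0.999/M$ | $\Omega(M)$ | Sum |
|---|---|---|---|
| $[1.4,1.5]$ | 0.666 | 0.064 | 0.730 |
| $[1.5,1.6]$ | 0.624 | 0.108 | 0.732 |
| $[1.6,1.8]$ | 0.555 | 0.166 | 0.721 |
| $[1.8,2.5]$ | 0.399 | 0.321 | 0.720 |
| $[2.5,\infty)$ | 0 | 1.3 | 1.3 |

Every entry in the last column exceeds $0.713$. $\blacksquare$
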